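\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\A{\mathbb A}
\def\O{\mathcal O}\def\p{\mathfrak p}\def\P{\mathfrak P}\def\q{\mathfrak q}\def\g{\mathfrak g}
\def\E{\mathbf E}\def\F{\mathcal F}\def\U{\mathcal U}
\def\GL{{\rm GL}}\def\Gal{{\rm Gal}}\def\Sel{{\rm Sel}}\def\N{{\rm N}}
\def\Qbar{\overline{\Q}}

\title[Central values of twists]{On the non-vanishing of the central values\\ of twisted $L$-functions for $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Consider a cohomological cuspidal automorphic representation of $\GL_{2n}$ over a totally real field which has a Shalika model and whose standard $L$-function is critical at the centre. We prove that infinitely many of its twists by Hecke characters of finite order have non-zero central value. The signature of the characters can be prescribed, and finitely many representations can be treated at once. Nothing is assumed about the weight, the existence of ordinary primes, or the image of the Galois representations. The theorem applies in particular to all odd symmetric powers of non-CM Hilbert newforms of even weights. The proof combines a first occurrence argument in a tower of overconvergent Eisenstein series with a twisting theorem for Selmer groups.
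\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Pi$ be a unitary cohomological cuspidal automorphic representation of $\GL_{2n}$ over a totally real field $F$, and suppose that $\Pi$ has a Shalika model. The point $s=\frac12$ is critical for $L(s,\Pi)$. Grobner--Raghuram \cite{GR} showed that the values $L(\frac12,\Pi\otimes\chi)$, for $\chi$ of finite order, are algebraic multiples of periods which depend only on the signature of $\chi$. When $\Pi$ contributes to cohomology with constant coefficients there is no other critical point, and so one has to ask whether these numbers can all be zero. The same question arises for the $p$-adic $L$-functions of Ash--Ginzburg \cite{AG}, who had to assume the existence of a non-vanishing twist. The aim of this paper is to prove that such a twist always exists.

For $\GL_2$ this is due to Shimura \cite{Sh1} and Rohrlich \cite{Ro}. Analytic methods reach the central point for $\GL_3$ and $\GL_4$ over $\Q$, by work of Luo \cite{Luo} and Radziwi\l\l--Yang \cite{RY}. In higher degree the family of characters is too small, compared with the conductor, for these methods to apply. For general $n$, Dimitrov--Januszewski--Raghuram \cite[Thm.\ A]{DJR} deduced the non-vanishing from congruences between critical values. They need a second critical point, and a prime at which $\Pi$ is ordinary for the parabolic subgroup of type $(n,n)$. The first condition excludes, for instance, the symmetric powers of elliptic curves. The second is an open problem in general; even for Ramanujan's $\Delta$ the infinitude of ordinary primes is very recent \cite{Ord}.

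\smallskip

Our main result is Thm.\ \ref{thm:main}. {\it Let $\Pi_1,\dots,\Pi_t$ be representations as above, of arbitrary ranks and weights. Then there are infinitely many Hecke characters $\chi$ of $F$, of finite order and of any given signature, such that}
$$
L(\tfrac12,\Pi_1\otimes\chi)\cdots L(\tfrac12,\Pi_t\otimes\chi)\ \neq\ 0 .
$$

Let us describe the proof. We fix a CM quadratic extension $K/F$ and transfer $\Pi$ to a holomorphic cusp form on ${\rm U}(n,n)$. Restrict a Siegel Eisenstein series of weight $2n$ from ${\rm U}(2n+r,2n+r)$ to ${\rm U}(n,n)\times{\rm U}(n+r,n+r)$, and project to $\Pi$ in the first variable. For $r=0$ the doubling method shows that the outcome is a multiple of $L(\frac12,\Pi_K\otimes\chi_K)$. For $r>0$ we construct the Eisenstein series as an overconvergent $p$-adic form. The resulting forms behave like the tower of theta lifts of Rallis \cite{Ra}: each is the constant term of the next, and hence the first non-zero one is cuspidal. We show in Prop.\ \ref{prop:top} that the tower is non-zero for large $r$. So, if the central value vanishes, there is a $p$-adic cusp form with reducible Galois representation. Ribet's method then yields a non-zero class in one of countably many Selmer groups; see Thm.\ \ref{thm:converse}.

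The use of Eisenstein series on unitary groups to produce Selmer classes from a central zero goes back to Skinner--Urban \cite{SU}; see also Bella\"iche--Chenevier \cite{BC}. Closest to Thm.\ \ref{thm:converse} is a theorem of Wan \cite{Wan}, which allows twists that are not self-dual. Wan works with $r=1$ and assumes ordinarity, residual irreducibility and a gap in the Hodge--Tate weights. We let $r$ grow, which reduces the non-vanishing of the Eisenstein series to the basis problem for theta series, in the spirit of B\"ocherer \cite{Bo}. The price is that we do not know in which Tate twist the Selmer class will appear.

We pay this price in Sect.\ \ref{sect:selmer}, where we find one character $\chi$ for which the Selmer groups of {\it all} Tate twists vanish. The idea of lowering Selmer ranks by ramified twists is that of Mazur--Rubin \cite{MR}. To avoid residual hypotheses we pass to a limit over the auxiliary primes, as in the Taylor--Wiles method. It then suffices that the $p$-adic Galois representation of $\Pi$ be irreducible, for a single prime $p$ which splits completely in $K$ and at which the Satake parameters are distinct. Irreducibility is not known in general. The primes provided by Patrikis--Taylor \cite{PT} need not have distinct Satake parameters, but in Sect.\ \ref{sect:prime} we use them to construct a prime which does.

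Sect.\ \ref{sect:compl} contains applications to symmetric powers, to modular symbols and periods, and to $p$-adic $L$-functions. We say nothing about representations which are not essentially self-dual, and we have no bound for the conductor of $\chi$.

\section{Notation and conventions}

\subsection{}
Throughout, $F$ is totally real of degree $d$, and $G_L$ is the absolute Galois group of a field $L$. We regard $\Qbar$ as a subfield of $\C$, with complex conjugation $c$. Frobenius elements are geometric, and $\Q_p(-1)$ has Hodge--Tate number $1$. Hecke characters of finite order are identified with Galois characters. Once a prime $p$ and an embedding $\Qbar\subset\Qbar_p$ have been chosen, we extend the latter to an isomorphism $\C\cong\Qbar_p$.

\subsection{}\label{sect:Pi}
The letter $\Pi$ denotes a unitary cohomological cuspidal automorphic representation of $\GL_{2n}(\A_F)$ with an $(\eta,\psi)$-Shalika model. A cohomological representation with a Shalika model has a critical centre exactly when its purity weight is even, and it is then an integral Tate twist of such a $\Pi$. The highest weight of $\Pi$ at $v|\infty$ has the form $(\lambda_{v,1},\dots,\lambda_{v,n},-\lambda_{v,n},\dots,-\lambda_{v,1})$ for a partition $\lambda_v$. We have $\Pi^\vee\cong\Pi\otimes\eta^{-1}$, and $\eta$ is totally even of finite order \cite[Lem.\ 3.6.1]{GR}.

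All local components of $\Pi$ are tempered \cite{Ca}. By \cite[Thm.\ 2.1.1]{BLGGT} there is a compatible system $(V_\mathfrak l)$ of semisimple representations of $G_F$, pure of weight $-1$, whose Frobenius eigenvalues at $v$ are the Satake parameters of $\Pi_v$ multiplied by $q_v^{-1/2}$. This also holds for the crystalline Frobenius at the unramified places above $\mathfrak l$. Each $V_\mathfrak l$ has a perfect alternating pairing $\langle\ ,\ \rangle$ with values in $\eta(1)$. At every embedding of $F$ the Hodge--Tate numbers are distinct, and exactly $n$ of them are negative, namely $j-1-n-\lambda_{v,j}$ for $1\le j\le n$.

\subsection{}\label{sect:K}
Let $K=FK_0$, where $K_0$ is imaginary quadratic and ramified at a prime at which $F$ and $\Pi$ are unramified. Let $\varepsilon$ be the character of $K/F$. A subscript $K$ denotes base change. Choose a finite-order Hecke character $\xi$ of $K$ with $\xi\xi^c=\eta_K$, cf.\ \cite[Lem.\ 4.1.4]{CHT}. Its restriction to $\A_F^\times$ is totally even, hence equal to $\eta$. The representation
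$$\Sigma:=\Pi_K\otimes(\xi^c)^{-1}$$
is cuspidal and conjugate self-dual.

\subsection{}\label{sect:groups}
Let $G_g={\rm U}(g,g)$ be the quasi-split unitary group of $K/F$, and write $m(A)={\rm diag}(A,A^{*-1})$ for $A\in\GL_g$ over $K$. A weight $\kappa$ is an irreducible algebraic representation of $\prod_{v|\infty}\GL_g\times\GL_g$. For even $k$, the scalar weight $k$ has automorphy factor $\det(CZ+D)^k\det(\gamma)^{-k/2}$. Its twist by a pair of families of partitions is written $k+(\mu,\nu)$. A holomorphic form of weight $\kappa$ has Fourier coefficients $a(T,h)$, indexed by hermitian matrices $T\ge0$ and $h\in G_g(\A_f)$, which satisfy
\begin{equation}\label{eq:cov}
a(T,m(A)h)=\kappa(A)\,a(A^*TA,h),\qquad A\in\GL_g(K).
\end{equation}
Here $\kappa(A)=\N_{K/\Q}(\det A)^{-k/2}$ in scalar weight $k$. By Mok \cite{Mok}, $\Sigma$ is the base change of a cuspidal representation $\sigma$ of $G_n(\A)$ which is generated by holomorphic forms of weight
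$$\kappa_0:=2n+(\lambda,\lambda)$$
and is unramified wherever $K$ and $\Sigma$ are. Every cuspidal representation with base change $\Sigma$ is tempered at all places.

\section{The choice of the prime $p$}\label{sect:prime}

\subsection{Three known results}
For a CM field $F'\supset F$ and a constituent $W$ of $V_\mathfrak l|_{G_{F'}}$, put $W^*=(W^c)^\vee\otimes\eta(1)$. The constituents have multiplicity one. Hence $W\cong W^*$ if and only if the symmetric form $\langle x,cy\rangle$ is non-degenerate on $W$, and $W$ is then polarized and totally odd. Each of the following holds for all $\ell$ in a set of primes of density one and for $\mathfrak l|\ell$.
\begin{enumerate}
\item[(I1)] For a suitable CM coefficient field $M$, the representation $V_\mathfrak l$ is irreducible whenever $\mathfrak l$ is a place of $M$ fixed by $c$ \cite[Thm.\ 1.7]{PT}.
\item[(I2)] For given $F'$, an irreducible constituent $W\cong W^*$ of $V_\mathfrak l|_{G_{F'}}$ belongs to a compatible system \cite[Lem.\ 1.4.3, Prop.\ 5.3.2, Thm.\ 5.5.1]{BLGGT}.
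\item[(I3)] Let $\mathbf G/\Q_\ell$ be the Zariski closure of the image of $G_F$ in the sum of finitely many of our systems over all $\mathfrak l|\ell$. The simply connected cover of the derived group of $\mathbf G^\circ$ has a semisimple model $\mathcal G/\Z_\ell$ which is normalized by $G_F$ and such that $\mathcal G(\Z_\ell)$ maps into the image of $G_F$. This is Larsen's theorem, see \cite[Prop.\ 5.2.2]{BLGGT}.
\end{enumerate}
We also use Serre's theorem that the kernel of $G_F\to\mathbf G/\mathbf G^\circ$ does not depend on $\ell$.

\subsection{Irreducibility at split primes}

\begin{prop}\label{prop:prime}
Let $\Pi_1,\dots,\Pi_t$ be as in Sect.\ \ref{sect:Pi} and let $L_0$ be a number field. There are infinitely many primes $p$, split completely in $L_0$, with an embedding $\Qbar\subset\Qbar_p$, such that for every $i$ the $p$-adic representation of $\Pi_i$ is irreducible and $\Pi_i$ has distinct Satake parameters at all $\p|p$.
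\end{prop}

\begin{proof}
Let $V$ stand for any of the $t$ systems. All choices below are made for all of them together. We divide the proof into four steps.

\smallskip
\emph{Step 1: The fields $M$, $L$ and $F'$.}
The Hodge--Tate numbers are distinct, so by Sen's theorem a maximal torus of the monodromy group has distinct weights on $V_\mathfrak l$. Hence there is a place $v_1$ of $F$ at which no quotient of two Frobenius eigenvalues is a root of unity. Enlarge $M$ to an imaginary Galois CM field containing these Weil numbers. A constituent $W$ of the restriction of $V_\mathfrak l$ to an open subgroup is determined by any one of its eigenvalues on a power of ${\rm Frob}_{v_1}$. Therefore, as in \cite{PT}, for $s\in G_{\Q_\ell}$ acting on the coefficients,
\begin{equation}\label{eq:coeff}
{}^sW\cong W\ \text{ if }s|_M=1,\qquad {}^sW\cong W^\vee(1)\ \text{ if }s|_M=c .
\end{equation}
Let $L/\Q$ be a finite Galois extension containing $L_0FM$ over which the characters $\eta$ are trivial and the groups $\mathbf G$ are connected. Let $F'$ be its maximal CM subfield. The group $\Gal(L/F')$ is generated by the products of two complex conjugations.

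Choose $\ell$ satisfying (I1)--(I3), and an embedding $\Qbar\subset\Qbar_\ell$ such that a Frobenius element $\phi\in G_{\Q_\ell}$ induces $c$ on $L$. Let $\mathfrak l$ be the corresponding place, and let $R$ be an irreducible constituent of $V_\mathfrak l|_{G_L}$. For an embedding $\tau:L\to\Qbar_\ell$ we have $\phi\tau=\tau c_\tau$ with a complex conjugation $c_\tau$, and every complex conjugation arises in this way. By \eqref{eq:coeff}, the constituents $R$ and $(R^{c_\tau})^\vee(1)$ have the same Hodge--Tate numbers at $\tau$, so they are isomorphic. It follows that $R$ is stable under $G_{F'}$ and that $R\cong R^*$. By (I2) it belongs to a compatible system of $G_{F'}$. The system $V|_{G_{F'}}$ is the sum of these systems, and by (I1) the group $G_F$ permutes them transitively. So the member of $V$ at a given place is irreducible as soon as the members of all the systems $R$ are.

\smallskip
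\emph{Step 2: A Frobenius eigenvalue in $\Q_\ell$.}
Borel pairs of $\mathcal G$ exist over $\Z_\ell$ and are conjugate under $\mathcal G(\Z_\ell)$. By (I3), some element $g_0$ in the image of $cG_L$ therefore normalizes a Borel pair $(\mathbf B,\mathbf T)$ of $\mathbf G^\circ$. It fixes the sum $\nu$ of the positive coroots. For $x\in\Z_\ell^\times$ put $g_x=g_0\nu(x)$. Then $g_x^2\in\mathbf T$, and its eigenvalues on $R$ are
$$\mu(g_0^2)\,x^{2\langle\mu,\nu\rangle},$$
where $\mu$ runs through the weights of $R$. The highest weight $\mu_0$ gives the only monomial of maximal degree in $x$.

For any $g\in cG_L$ the characteristic polynomial of $g^2$ on $R$ lies in $\Q_\ell[X]$. Indeed, ${}^\phi R\cong R^c$ on $G_L$, and $cg^2c^{-1}$ is conjugate to $g^2$ in $G_L$. Hence the monomial of maximal degree has its coefficient in $\Q_\ell$. For general $x$ the element $g_x^2$ is regular and $\mu_0(g_x^2)$ is a simple eigenvalue. These conditions are open, and a simple root in $\Q_\ell$ persists by Hensel's lemma. By Chebotarev's theorem there is thus a Frobenius element $g\in cG_L$ with the following property: $g^2$ has on every $R$ a simple eigenvalue $\alpha_R\in\Q_\ell$, which is the value of an extremal weight. The element $g^2$ is a Frobenius element of $L$, so $\alpha_R$ is a Weil number. The automorphism $s=c\phi$ of $\Qbar$ satisfies
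$$s\in G_L,\qquad s(\alpha_R)=\overline{\alpha_R}\quad\text{for all }R.$$

\emph{Step 3: The prime $p$.}
Consider the elements of $G_L$ which agree with $s$ on all $\alpha_R$. They form an open set, which is Zariski dense in $\mathbf G^\circ$, as is each of its conjugates under $G_\Q$. Outside a closed subset of measure zero, all $G_\Q$-conjugates of such an element have distinct eigenvalues on $V_\mathfrak l$. So there is a set of primes $p$ of positive density, each with an embedding $\Qbar\subset\Qbar_p$, such that $p$ splits completely in $L$, the Satake parameters above $p$ are distinct, and some element of $G_{\Q_p}$ maps every $\alpha_R$ to $\overline{\alpha_R}$. Take $p$ in this set and satisfying (I2).

\smallskip
\emph{Step 4: Irreducibility.}
Let $R_p$ be the $p$-adic member of the system $R$, and let $W\subset R_p$ be the irreducible constituent on which $g^2$ has the eigenvalue $\alpha_R$. By \eqref{eq:coeff} it also has the eigenvalue $\overline{\alpha_R}$ there. By purity, $\alpha_R$ is then an eigenvalue of $g^2$ on $W^*\subset R_p^*\cong R_p$. As $\alpha_R$ is simple, $W\cong W^*$. By (I2), $W$ has an $\mathfrak l$-adic companion $W_\mathfrak l$. The characteristic polynomial of every element on $W_\mathfrak l$ divides the one on $R$.

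The Zariski closure of $G_L$ in $\GL(R)\times\GL(W_\mathfrak l)$ is reductive, and the kernel of its projection to $\GL(R)$ is unipotent, hence trivial. So $W_\mathfrak l$ is an algebraic representation of $\mathbf G^\circ$ whose weights are among those of $R$. Since $\alpha_R$ is an eigenvalue of $g^2$ on $W_\mathfrak l$, an extremal weight of $R$ occurs in it. Therefore $W_\mathfrak l$ contains $R$, and $W=R_p$.
\end{proof}

\subsection{A refinement}\label{sect:refine}
Let $p$ be as in Prop.\ \ref{prop:prime}, with $L_0=K$. We assume that $p$ is odd and that $\Pi$ and $\xi$ are unramified above $p$. From now on $V$ is the $p$-adic representation of $\Pi$. Its restriction to $G_K$ is irreducible, since $V\not\cong V\otimes\varepsilon$ by the choice of $K_0$.

For $\p|p$, the Frobenius eigenvectors give a symplectic basis of $D_{\rm cris}(V^\vee(1))$, and ${\rm Fil}^0$ is Lagrangian. Every Lagrangian subspace is transverse to some coordinate Lagrangian. Choose one which is transverse to ${\rm Fil}^0$. It corresponds to a saturated $(\varphi,\Gamma)$-submodule
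$$D_\p^+\subset D_{\rm rig}(V^\vee(1)|_{G_{F_\p}})$$
of rank $n$, whose Hodge--Tate numbers are the $n$ negative ones. Its Frobenius eigenvalues are $p^{-1/2}J_\p$, where $J_\p\sqcup\eta(\p)^{-1}J_\p^{-1}$ is the set of Satake parameters of $\Pi^\vee_\p$.

\section{Behaviour of Selmer groups under twisting}\label{sect:selmer}

\subsection{The statement}
Let $S$ be a finite set of finite places of $F$, prime to $p$. Let $\mathcal X$ be a finite set of pairs $(X,e)$, where $e\in\{1,2\}$ and $X$ is an absolutely irreducible representation of $G_F$ over a finite extension $E/\Q_p$, unramified outside $S$ and $p$. Suppose that subspaces $L_\p(X,i)\subset H^1(F_\p,X(i))$ are given for all $i\ge1$ and $\p|p$.

Let $\theta$ be a character of finite order which is trivial on all $G_{F_\p}$. We denote by $\Sel(X(i)\otimes\theta^{-e})$ the space of classes which are unramified outside $S$, $p$ and the conductor of $\theta$, and which lie in $L_\p(X,i)$ at every $\p|p$.

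\begin{prop}\label{prop:twist}
Assume the following.
\begin{enumerate}
\item[(S1)] The ring of $S$-integers of $F$ is principal. For $v\in S$, no $X$ has a trivial subquotient on the inertia group at $v$.
\item[(S2)] $\sum_{\p|p}\big(\dim L_\p(X,i)-\dim H^0(F_\p,X(i))\big)\le\sum_{v|\infty}\dim H^0(F_v,X(i))$ for all $X$ and $i$.
\item[(S3)] Some inertia element $\sigma_0$ at a place of $S$, of pro-order prime to $p$, acts on each $X$ by a scalar $u_X\ne\pm1$.
\end{enumerate}
Then there is a character $\theta$ of $p$-power order, locally trivial at $S$, $p$ and $\infty$, such that $\Sel(X(i)\otimes\theta^{-e})=0$ for all $(X,e)\in\mathcal X$ and all $i\ge1$.
\end{prop}

\subsection{Proof of Prop.\ \ref{prop:twist}}
Fix stable lattices over the integers $\O$ of $E$, and let $F_1$ be the field cut out by their reductions and by $\mu_p$. For a finite set $Q$ of places, let $G(Q)$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F_1$ unramified outside $S\cup Q$ and $p$. By class field theory its number of generators is bounded in terms of $|Q|$. Put $G=G(\emptyset)$.

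\smallskip
\emph{Step 1: A compact family.}
Let $\tilde L_\p$ be the space of local cocycles with class in $L_\p$. Evaluation on finitely many topological generators of $G_{F_\p}$ makes it a point of a Grassmannian over $E$. Let $\mathcal C$ be the closure of the set of all data $(X,e,\epsilon_{\rm cyc}^i,(\tilde L_\p(X,i))_\p)$. This is a compact space. A point $z\in\mathcal C$ defines a twist $X_z$ of some $X$, local conditions, and a Selmer group $\Sel_z$. Condition (S2) holds for $z$, because its left-hand side equals $\sum_\p(\dim\tilde L_\p-\dim X)$.

Let $\delta=\max_z\dim\Sel_z$, and suppose that $\delta>0$. We will find a character $\theta$ as in the statement after twisting by which this maximum is smaller. The hypotheses are preserved if we add the places where $\theta$ ramifies to $S$ and enlarge $E$. So the proposition will follow by induction.

\smallskip
\emph{Step 2: Finitely many test elements.}
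Let $F_\infty$ be generated over $F$ by all $p$-power roots of the units away from $S$ and $p$, and let $H\subset G$ be the subgroup acting trivially on $F_\infty$ and on all $X$. The group $G/H$ is $p$-adic analytic, hence finitely presented. So $H$ is topologically generated by the conjugates of a finite set. Let $\mathcal A$ consist of the conjugates of that set by the words of length at most $2\max\dim X$ in fixed generators of $G$. Let $\sigma_1,\dots,\sigma_k$ be the elements $\sigma_0[a,b]$ with $a,b\in\mathcal A\cup\{1\}$.

Suppose that $\Sel_z\ne0$. By (S1), (S2) and the Greenberg--Wiles formula the dual Selmer group is also non-zero. Take cocycles $x$ and $y$, with values in $X_z$ and $X_z^\vee(1)$, which represent non-zero classes of the two groups. As $u_X\ne1$, we may arrange that $x(\sigma_0)=y(\sigma_0)=0$. Then $x$ and $y$ vanish on all $\sigma_j$. All local invariants of $y\cup x$ vanish, so $y\cup x=d\omega$ for a cochain $\omega:G\to E(1)$. We claim that
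\begin{equation}\label{eq:omega}
\omega(\sigma_j)\ne0\quad\text{for some }j.
\end{equation}
The element $\sigma_0$ is central in $G/H$ and acts by non-trivial scalars, so $x$ and $y$ remain non-zero on $H$. Since $u_X\neq u_X^{-1}$, the irreducible representations $X_z$ and $X_z^\vee(1)$ are not isomorphic. Hence $(x,y)(H)$ spans $X_z\oplus X_z^\vee(1)$, and so does $(x,y)(\mathcal A)$. But
$$\omega(\sigma_0[a,b])-\omega(\sigma_0)=\pm\big(\langle y(a),x(b)\rangle-\langle y(b),x(a)\rangle\big),$$
and this proves \eqref{eq:omega}.

\smallskip
\emph{Step 3: Passage to a limit.}
For $N\ge1$ choose distinct primes $Q_N=\{\q_{1,N},\dots,\q_{k,N}\}$ whose Frobenius elements in $G$ tend to $\sigma_1,\dots,\sigma_k$. As the $\sigma_j$ fix $F_\infty$, we can do this in such a way that class field theory gives homomorphisms $\psi_{j,N}:G(Q_N)\to\Z/p^N$ which are totally ramified at $\q_{j,N}$, unramified elsewhere, and locally trivial at $S$ and $p$.

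Let $\Gamma$ be a free profinite group of large finite rank $b$. By Gasch\"utz's lemma, a fixed surjection $\Gamma\to G$ lifts to surjections $\Gamma\to G(Q_N)$, with kernels $R_N$. Lift to $\Gamma$ fixed generators of the decomposition groups at $S$ and $p$. After passing to a subsequence, these lifts converge, the $\psi_{j,N}$ converge to homomorphisms $\psi_j:\Gamma\to\Z_p$, and the $R_N$ converge in the Hausdorff topology to a closed normal subgroup $R_\infty$. Every finite quotient of $\Gamma/R_\infty$ is a quotient of $G(Q_N)$ for large $N$.

Put $\Lambda=\O[[Y_1,\dots,Y_k]]$ and $\Psi=\prod_j(1+Y_j)^{\psi_j}$. A cocycle of $\Gamma$ in $X_z\otimes\Psi^{-e}$ is given by its $b$ values on the generators. The conditions that it vanish on $R_\infty$ and lie in $\tilde L_\p$ for all $\p|p$ form a system $\mathcal M_z$ of linear equations over $\Lambda$.

At $Y=0$ the solutions are the cocycles of $G$ with class in $\Sel_z$. Indeed, an integral solution modulo $p^m$ is a cocycle of $G(Q_N)$ for large $N$. It vanishes on the inertia group at $\q_{j,N}$, because $\N\q_{j,N}\equiv1$, Frobenius acts by $u_X$, and $u_X-1$ is a unit. So the solution space at $Y=0$ has dimension $\dim X+\dim\Sel_z$.

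\smallskip
\emph{Step 4: The generic solution space has dimension less than $\dim X+\delta$.}
This is clear if $\Sel_z=0$. Otherwise take $x,y,\omega$ and $j$ as in Step 2. If the assertion were false, the rank of $\mathcal M_z$ would be constant on the $Y_j$-axis near $0$, and $x$ would lift to a solution $x+Y_jx'$ modulo $Y_j^2$. After scaling, all these cochains are integral and $y$ is an integral coboundary at the places of $S$.

Reduce modulo $p^m$ and take $N$ large. As in Step 3, $x'$ is unramified at the primes of $Q_N$ other than $\q=\q_{j,N}$. With $\psi=\psi_{j,N}$ we have $dx'=e\,\psi\cup x$. The pointwise product $\psi y$ satisfies $d(\psi y)=-\psi\cup y-y\cup\psi$. Hence
$$w=y\cup x'-e\,(\psi y)\cup x+e\,\psi\cup\omega$$
is a $2$-cocycle of $G_F$ with values in $\O/p^m(1)$. At $S$ and $p$ we have $\psi=0$, so $w=y\cup x'$, and its invariant vanishes by the local conditions. At $\q$ the cocycles $x$ and $y$ vanish and $\omega$ is an unramified homomorphism. So the invariant of $w$ at $\q$ is a unit times $\omega(\sigma_j)$. Elsewhere $w$ is unramified. The reciprocity law gives $\omega(\sigma_j)\equiv0\bmod p^m$ for every $m$, contradicting \eqref{eq:omega}.

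\smallskip
\emph{Step 5: Specialization.}
By Step 4, each $\mathcal M_z$ has a non-zero minor $\Delta_z$ of size $(b-1)\dim X-\delta+1$. Write $\Delta_z=\pi^\mu\Delta'_z$, where $\pi$ is a uniformizer of $\O$ and $\pi\nmid\Delta'_z$. The equations can be chosen to vary continuously with $z$, so the same minor is congruent to $\Delta_z$ modulo $\pi^{\mu+1}$ on a compact neighbourhood of $z$. Finitely many such neighbourhoods cover $\mathcal C$.

Choose $a_1\ll\dots\ll a_k$ such that the finitely many series $\Delta'_z$ stay non-zero modulo $\pi$ under the substitution $1+Y_j=(1+Y)^{p^{a_j}}$. Then put $1+Y=\zeta$, a root of unity of large $p$-power order. The numbers $\zeta_j=\zeta^{p^{a_j}}$ are different from $1$, and $|\Delta'_z(\zeta_1-1,\dots,\zeta_k-1)|>|\pi|$. So our minors are bounded away from zero at this point, uniformly on $\mathcal C$. They involve finitely many elements of $R_\infty$, each of which is a limit of elements of $R_N$. For large $N$ the corresponding minors for the group $G(Q_N)$ and the character $\theta=\prod_j\zeta_j^{\psi_{j,N}}$ are therefore non-zero. Thus $\dim\Sel(X_z\otimes\theta^{-e})<\delta$ for all $z\in\mathcal C$. \qed

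\section{Overconvergent Siegel Eisenstein series}

Let $\chi$ be a finite-order Hecke character of $F$, unramified at $p$, with $\eta\chi^2\ne1$. Put
$$\tau=\xi\chi_K,\qquad\tau'=\tau|_{\A_F^\times}=\eta\chi^2.$$
Let $S$ be a finite set of finite places of $F$, prime to $p$, which contains the places above $2$ and those at which $K/\Q$, $\Pi$, $\xi$ or $\chi$ ramifies. We assume that the rings of $S$-integers of $F$ and $K$ are principal. All tame levels are neat, and hyperspecial outside $S$. Every connected component of the modular variety of $G_g$ then has a cusp $h=m(A)$ with $A\in\GL_g(K_S)$.

\subsection{Overconvergent forms}\label{sect:oc}
The modular variety of $G_g$ is a union of geometric components of a PEL Shimura variety with good reduction at $p$. Let $Y$ be the ordinary locus of its minimal compactification over $\C_p$; it is affinoid. Let $M(\kappa)\supset M^\dagger(\kappa)\supset S^\dagger(\kappa)$ be the spaces of $p$-adic, overconvergent, and overconvergent cuspidal forms of weight $\kappa$ on $Y$. We recall some standard facts; see \cite{Hi,Br,Ei}.

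\smallskip
(P1) A form in $M(\kappa)$ has Fourier coefficients $a(T,h)$ for $p$-integral $T$ and $h\in G_g(\A_f^p)$. Its norm is their supremum, and one cusp on each component suffices to compute it. Classical forms of Siegel parahoric level at $p$ lie in $M^\dagger(\kappa)$. There is a lift $\mathsf H$ of a power of the Hasse invariant, of scalar weight $h_0\equiv0\bmod2(p-1)$, whose expansions are congruent to $1$. The quotients $\F/\mathsf H^j$, with $\F$ classical of level prime to $p$, are dense in $M(\kappa)$. Those with $\F$ cuspidal are dense in $S^\dagger(\kappa)$.

\smallskip
(P2) Using \eqref{eq:cov}, we define $a(T,h\,m(A))$ for all $A\in\GL_g(K_p)/\GL_g(\O_{K,p})$. For a prime $\P|p$ of $K$ there is a power series $Z_\P(X)$ of commuting Hecke operators on $M^\dagger(\kappa)$ which replaces $a(T,h)$, for $p$-integral $T$, by
$$\sum_A(p^{1/2}X)^{{\rm ord}_\P\det A}\,a(T,h\,m(A)).$$
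The sum is over the integral matrices in $\GL_g(K_\P)/\GL_g(\O_\P)$. We say that a form has {\it refinement} $(B_\P)_\P$ if each $Z_\P(X)$ acts on it by $\prod_{\beta\in B_\P}(1-\beta X)^{-1}$. For a classical form in an unramified representation, $B_\P\sqcup B_{\overline\P}^{-1}$ is the set of Satake parameters of the base change at $\P$. If the representation is tempered, every such partition into two sets of size $g$ occurs.

\smallskip
(P3) Let $\varpi\in K_0$ generate a power of a prime above $p$, with $\tau_p(\varpi)=1$. The operator $U$ replaces $a(T,h)$ by $\kappa(\varpi)^{-1}a(T,h\,m(\varpi)_p)$. It is the normalized trace of a finite map $\phi:Y\to Y$ which lifts a power of Frobenius, and $U(\F^\phi\F')=\F\,U(\F')$. It improves overconvergence, and is compact on forms of a fixed small radius. In scalar weight it has norm at most $1$ on $M(k)$.

\smallskip
It follows that a form $\F\in M(k)$ with $U\F=\F$ is overconvergent. Indeed, write $\F=\lim\F_i$ with $\F_i\in M^\dagger(k)$. Then $\F=\lim_i\lim_jU^{j!}\F_i$, and the inner limits lie in the slope zero part of $M^\dagger(k)$, which is finite-dimensional.

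\subsection{A limit of Eisenstein series}
For even $k$ and a place $v$, let $I_{N,v}(k)$ be the representation of $G_N(F_v)$ obtained by unnormalized induction from the character $m(A)\mapsto\tau(\det A)|\det A|_K^{k/2}$ of the Siegel parabolic. Put $I_N(k)=\bigotimes_{v\in S}I_{N,v}(k)$. We identify these spaces for different $k$ by restriction to a maximal compact subgroup.

For $k>2N$, a vector $f\in I_N(k)$ and the spherical vectors outside $S$ define a holomorphic Eisenstein series of weight $k$. Let $E_N(f,k)$ be its product with
$$c_N(k)=\gamma_N\prod_{j=0}^{N-1}\big(\Gamma(k-j)(2\pi i)^{j-k}\big)^d\,L^S(k-j,\tau'\varepsilon^j).$$
For a suitable constant $\gamma_N\ne0$, its coefficients at $T>0$ are \cite[\S18]{Sh2}
\begin{equation}\label{eq:classical}
a(T,h)=\N_{F/\Q}(\det T)^{k-N}\prod_{v\nmid\infty}W_{T,v}(h_v).
\end{equation}
Here $W_{T,v}$ is the local Whittaker integral, multiplied by $\prod_jL_v(k-j,\tau'\varepsilon^j)$ if $v\notin S$. For $v\notin S$ we have $W_{T,v}(1)=F_v(T,\tau'(v)q_v^{-k})$, where $F_v(T,X)\in\Z[X]$ vanishes unless $T$ is integral. The coefficient of the unnormalized series at $({\rm diag}(T',0),h)$ is the coefficient at $(T',1)$ of the series of lower degree attached to the restriction of the $h$-translate of the section.

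At a split place $v$, with $\tau=(\tau_1,\tau_2)$, a Schwartz function $\Phi$ on $M_{N\times2N}(F_v)$ gives for $k\ge N$ the Godement section
\begin{equation}\label{eq:godement}
\gamma\longmapsto\tau_1(\det\gamma)|\det\gamma|^{k/2}\int_{\GL_N(F_v)}\Phi((0,x)\gamma)\,\tau'(\det x)|\det x|^k\,d^\times x .
\end{equation}
Its Whittaker integral is $\int\widehat\Phi(x,x^{-1}T)\,\tau'(\det x)|\det x|^{k-N}d^\times x$, where $\widehat\Phi$ is the partial Fourier transform. The spherical vector comes from the characteristic function of the integral matrices.

\begin{prop}\label{prop:eis}
Let $k$ be any even integer, $f\in I_N(k)$ and $k_i=k+h_0p^i$. The expansions of $E_N(f,k_i)$ converge to those of a form $\E_N(f)\in M^\dagger(k)$ with the following properties.
\begin{enumerate}
\item For $p$-integral $T>0$, the coefficient $a(T,h)$ is given by \eqref{eq:classical}, with the factors above $p$ replaced by $\tau'_p(\det T)|\det T|_p^{k-N}$.
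\item For given $h$, the coefficients $a({\rm diag}(T',0),h'h)$, with $h'\in G_{N-1}(\A_f^p)$, are those of a translate of some $\E_{N-1}(f')$, where $f'\in I_{N-1}(k)$. The translation is by the $G_{N-1}$-part of $h^S$ in the Iwasawa decomposition.
\item If $T$ is $p$-integral and $A\in\GL_N(K_p)$, then $a(T,h\,m(A))$ equals $\tau_p(\det A)|\det A|_K^{k/2}a(T,h)$ when $A^*TA$ is $p$-integral, and is zero otherwise. In particular $U\E_N(f)=\E_N(f)$.
\end{enumerate}
\end{prop}

\begin{proof}
For $v\nmid p$ and non-singular $T$ the Whittaker integral stabilizes on a compact subgroup. So it is a finite linear combination of values of $f$, whose coefficients are $p$-integral and depend on $k_i$ only through powers of $q_v^{k_i/2}$. It therefore converges, uniformly in $T$ and $h$. For $\p|p$, \eqref{eq:godement} gives
$$|\det T|_\p^{N-k_i}\,W_{T,\p}(1)=\tau'_\p(\det T)\sum_L\big(\tau'(\p)^{-1}p^{k_i-N}\big)^{{\rm length}(L/T\Z_p^N)},$$
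where $L$ runs through the lattices between $T\Z_p^N$ and $\Z_p^N$. The sum tends to $1$ uniformly. This proves (1).

By the functional equation, $c_N(k_i)/c_{N-1}(k_i)$ is the product of $L(N-k_i,(\tau'\varepsilon^{N-1})^{-1})$ and of factors which converge $p$-adically. The character is non-trivial and unramified at $p$, so this value converges by Deligne--Ribet \cite{DR}. Induction on $N$ now shows that the singular coefficients converge uniformly, and gives (2). Hence $E_N(f,k_i)/\mathsf H^{p^i}$ converges in $M(k)$.

For $T>0$, assertion (3) follows from the same limit and from the identity
$$W_{T,v}(m(A))=\tau(\overline{\det A})^{-1}|\det A|_K^{N-k_i/2}\,W_{A^*TA,v}(1).$$
For singular $T$, one first moves $A$ into the stabilizer of the kernel of $T$ by the Iwasawa decomposition. The block acting on the kernel then contributes the inducing character, and the other block is treated as before. Finally, $\E_N(f)$ is overconvergent because it is fixed by $U$.
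\end{proof}

\subsection{Two lemmas}
\begin{lem}\label{lem:classical}
If $k=N$, then $\E_N(f)$ is the value at the centre $s=0$ of a classical Siegel Eisenstein series for the character $\tau$, of parahoric level at $p$.
\end{lem}

\begin{proof}
At $\p|p$ take the section \eqref{eq:godement} for which $\widehat\Phi$ is the characteristic function of $M_N(\Z_p)\times\GL_N(\Z_p)$. It is fixed by the Siegel parahoric subgroup, and its Whittaker integral is $\tau'_\p(\det T)$ for integral $T$ and zero otherwise. The Eisenstein series is regular at $s=0$. Its value there is a holomorphic form of weight $N$, because the archimedean vector of weight $N$ is killed by the lowering operators. As $c_N(N)$ is finite and non-zero, a multiple of this form has the same non-singular coefficients as $\E_N(f)$. Let $\F\in M(N)$ be the difference.

We show that $\F=0$ by an argument of Freitag's type, cf.\ \cite{BK}. Suppose not, and let $j<N$ be the largest rank of a matrix with a non-zero coefficient, say $a({\rm diag}(T',0),h)\ne0$ with $T'>0$ of size $j$. Restrict $\F$ to $G_{N-1}\times G_1$ and take the coefficient of ${\rm diag}(T',0)$ in the first variable. This gives a $p$-adic Hilbert modular form of weight $N$. By the maximality of $j$ its expansion is
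$$\sum_{x\in K^j}b(x)\,q^{x^*T'^{-1}x},\qquad b(0)\ne0,$$
and by \eqref{eq:cov} the function $b$ is periodic and supported on a lattice. So it is also a classical theta series of weight $j$. A non-zero function on the Igusa tower cannot have two different weights, and we have a contradiction.
\end{proof}

Given a Schwartz function $\Phi$ on the hermitian matrices over $K_S$, there is a section $f^\Phi\in I_N(k)$, supported in the big cell, with $\prod_{v\in S}W_{T,v}(1)=\Phi(T)$. It is fixed by an open subgroup independent of $k$. The singular coefficients of $\E_N(f^\Phi)$ at the cusps $m(A)$ vanish. Let $\E^{(k)}$ denote $\E_n(f^\Phi)$ in weight $k$, where $\Phi=\Phi_0$ is the characteristic function of the integral matrices. This form is non-zero on every component: take for $T$ a sufficiently divisible scalar matrix which is a unit outside $S$.

\begin{lem}\label{lem:continuity}
Put $e_u=\mathsf H^u\E^{(-h_0u)}$. If the integer $u$ tends to $0$ in $\Z_p$, then $e_u\to e_0$ on a fixed strict neighbourhood of $Y$.
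\end{lem}

\begin{proof}
By Prop.\ \ref{prop:eis}(1) we have convergence on $Y$. The form $e_u$ is fixed by $U\circ(\mathsf H^\phi/\mathsf H)^u$. On the forms of a small fixed radius these operators are compact and converge to $U$. They improve overconvergence, so all $e_u$ have this radius. If the norms of the $e_u$ were unbounded, a subsequence of their normalizations would converge, by compactness, to a non-zero form vanishing on $Y$. So they are bounded, and compactness gives the convergence.
\end{proof}

\section{The first occurrence}

\subsection{Differential operators}\label{sect:diff}
From now on $k=2n$, $r\ge0$, $g=n+r$ and $N=n+g$. We write
$$T=\begin{pmatrix}T_1&R\\R^*&T_2\end{pmatrix}$$
with blocks of sizes $n$ and $g$. Let $\g_1$ and $\g_2$ be the complexified Lie algebras of $G_n(F_\infty)$ and $G_g(F_\infty)$. The polynomial ring $\C[T]$ is the generalized Verma module of $G_N$ of lowest weight $k$. Let $\mathcal P_r$ be the space of embeddings of the type $\kappa_0$ into the vectors of $\C[T]$ killed by the lowering operators of $\g_1$. We view its elements as vector-valued polynomials.

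Filter $\C[T]$ by the degree in $R$ and $R^*$. By Cauchy's formula, the graded pieces are the tensor products of the Verma modules of $\g_1$ and $\g_2$ of weight $k+(\mu,\nu)$. Each pair $(\mu,\nu)$ with at most $n$ parts occurs once. Since $k=2n$, these $\g_1$-modules are holomorphic discrete series with distinct infinitesimal characters. So the filtration splits, and we obtain two facts.
\begin{enumerate}
\item[(D1)] The $\g_1$-module $\C[T]$ is semisimple.
\item[(D2)] $\mathcal P_r$ is generated over $\C[T_2]$ by the components of one polynomial $P_r$, which is of lowest weight $k+(\lambda,\lambda)$ for both $\g_1$ and $\g_2$.
\end{enumerate}
The polynomial $P_r$ defines an algebraic differential operator from forms of weight $k$ on $G_N$ to forms on $G_n\times G_g$ \cite{Ha}. It multiplies $a(T,h)$ by $P_r(T)$ and sums over $R$. Being algebraic, it preserves overconvergence. Hence for all $P\in\mathcal P_r$, $T_2\geq 0$ and $h_2\in G_g(\A_f^p)$ there is a form
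$$\E(f,P,T_2,h_2)\in M^\dagger(\kappa_0)$$
on $G_n$ whose coefficient at $(T_1,h_1)$ is $\sum_RP(T)\,a(T,(h_1,h_2))$, where $a$ denotes the coefficients of $\E_N(f)$.

\subsection{A linear form}
Fix a tame level $\U$ for $G_n$ which fixes a non-zero vector of $\sigma$ and the sections $f^{\Phi_0}$. By the tame Hecke algebra we mean the spherical Hecke algebra at the split places whose residue characteristic is prime to $S$ and $p$. Give $\sigma$ the refinement
\begin{equation}\label{eq:B}
B_\P=\xi(\overline\P)^{-1}\eta(\p)J_\p\qquad(\P|\p).
\end{equation}
This is a refinement by the last sentence of Sect.\ \ref{sect:refine}. The generalized eigenspace in $M^\dagger(\kappa_0)$ for this refinement and the tame eigenvalues of $\sigma$ is a non-zero direct summand of finite dimension. So there is a continuous linear form $\ell\ne0$ on $M^\dagger(\kappa_0)$ which is an eigenvector with these eigenvalues. Let $\alpha\ne0$ be its eigenvalue for $U$.

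A form of weight $\kappa_0$ in the generalized tame eigenspace of $\sigma$, whether classical or overconvergent, is cuspidal. Indeed, its singular coefficients lie in a representation induced from ${\rm Res}_{K/F}\GL_1\times G_{n-1}$. By \eqref{eq:cov} the first factor acts with normalized exponent $\lambda_{v,n}+\frac12\ne0$, whereas $\sigma$ is tempered. In particular $\ell$ is non-zero on $S^\dagger(\kappa_0)$.

We say that {\it $\ell$ occurs in degree $r$} if
$$\ell\big(\E(f,P,T_2,h_2)\big)\ne0$$
for some $f\in I_{2n+r}(2n)$ fixed by $\U$, and some $P\in\mathcal P_r$, $T_2$ and $h_2$.

\subsection{The two ends of the tower}

\begin{prop}\label{prop:bottom}
If $L(\frac12,\Pi_K\otimes\chi_K)=0$, then $\ell$ does not occur in degree $0$.
\end{prop}

\begin{proof}
By Lem.\ \ref{lem:classical} the forms in question are classical. It suffices to show that they are orthogonal to all cusp forms with the tame eigenvalues of $\sigma$. Such cusp forms have base change $\Sigma$. The Petersson product is a Fourier coefficient of a doubling integral at $s=0$; see \cite{Li,Ya}. This integral is the product of finitely many local integrals with
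$$\frac{L^{S'}(s+\frac12,\Sigma^\vee\otimes\tau)}{\prod_{j=0}^{2n-1}L^{S'}(2s+2n-j,\tau'\varepsilon^j)},$$
where $S'$ consists of $S$ and the places above $p$ and $\infty$. The local integrals converge at $s=0$ because the representations are tempered. The denominator is non-zero at $s=0$, and $\Sigma^\vee\otimes\tau=\Pi_K\otimes\chi_K$.
\end{proof}

\begin{prop}\label{prop:top}
The linear form $\ell$ occurs in some degree.
\end{prop}

\begin{proof}
Suppose that it does not. The proof has four steps.

\smallskip
\emph{Step 1: $\ell$ kills the products of theta series with Eisenstein series.}
Let $g$ be even, and let $T_2>0$ be unimodular outside $S$. Let $\mathsf P(R)$ be a polynomial of type $(\lambda,\lambda)$ which is pluriharmonic for the form $RT_2^{-1}R^*$. This means that it is of lowest weight in the quotient of the $\g_1$-module $\C[T]$ obtained by fixing $T_2$. By (D1) it is the specialization of some $P\in\mathcal P_r$.

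Let $\varphi$ be a Schwartz function on $M_{n\times g}(K_S)$, fixed by $\U$ in the Weil representation with trivial splitting character. Put $T'=T_1-RT_2^{-1}R^*$, and choose $\Phi$ which equals $\varphi(R)\Phi_0(T')$ on the matrices with lower right block $T_2$. For $v\notin S$ the matrix $T$ is integral if and only if $R$ and $T'$ are, and in that case $F_v(T,X)=F_v(T',q_v^gX)$. Moreover $\det T=\det T'\det T_2$. Comparing coefficients at the cusps $m(A)$ by means of Prop.\ \ref{prop:eis}(1), we find that
$$\E(f^\Phi,P,T_2,1)=C\cdot\Theta(T_2,\varphi,\mathsf P)\cdot\E^{(2n-g)},\qquad C\ne0.$$
Here $\Theta(T_2,\varphi,\mathsf P)$ is the theta series of weight $g+(\lambda,\lambda)$ with expansion $\sum\varphi(R)\mathsf P(R)q^{RT_2^{-1}R^*}$, the sum being over the matrices $R$ integral outside $S$. We may average $f^\Phi$ over $\U$. So $\ell$ kills the right-hand side.

\smallskip
\emph{Step 2: The basis problem.}
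For large even $g$, every cusp form of weight $g+(\lambda,\lambda)$ and level $\U$, prime to $p$, is a linear combination of these theta series. To see this, consider the theta lift from $G_n$ to the unitary group of the standard positive definite space of dimension $g$. All lattices in it are free over the $S$-integers, so the values of the theta kernel are among our series. In the Rallis inner product formula \cite{Li,Ic} the Euler product converges absolutely. The factors at $S$ can be made non-zero because we are in the stable range there, and those at infinity by Kashiwara--Vergne \cite{KV}. So no non-zero cusp form is orthogonal to all the theta series. Their span is stable under the tame Hecke algebra, and in large weight this algebra separates the cusp forms from their orthogonal complement. The claim follows.

\smallskip
\emph{Step 3: $\ell$ kills $e_0S^\dagger(\kappa_0)$.}
Let $\F$ be a classical cusp form of weight $\kappa_0+jh_0$ and level prime to $p$. Apply Steps 1 and 2 to $\F\mathsf H^{u-j}$, with $g=2n+uh_0$ and $u$ large. This gives $\ell(\F\mathsf H^{-j}e_u)=0$. Let $u$ tend to $0$ in $\Z_p$, and use Lem.\ \ref{lem:continuity} and (P1).

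\smallskip
\emph{Step 4: The support of $\ell$.}
Let $\mathcal J$ be the ideal of those $a\in M^\dagger(0)$ for which $\ell(aS^\dagger(\kappa_0))=0$, and let $Z\subset Y$ be its zero set. We have $e_0\in\mathcal J$. For $a\in\mathcal J$, $b\in M^\dagger(0)$ and $\F\in S^\dagger(\kappa_0)$,
$$\ell(U(ab)\F)=\ell(U(ab\F^\phi))=\alpha\,\ell(ab\F^\phi)=0 .$$
So $U(ab)\in\mathcal J$. Away from the boundary $\phi$ is \'etale and $U$ is a multiple of the sum over its fibres. Hence, if $y\in Z$ is not a boundary point, then $\phi^{-j}(y)\subset Z$ for all $j$.

In Serre--Tate coordinates these fibres are cosets of the $p^m$-torsion subgroups of the formal torus, with $m\to\infty$. They lie in finitely many residue discs. A bounded function of norm $1$ which vanishes on such a coset has a reduction which vanishes to order at least $p^m$. So $e_0$ vanishes on a residue disc, and hence on a component of $Y$, which is not the case.

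Thus $Z$ lies in the boundary, and $\mathcal J$ contains a power $\mathcal I^m$ of the ideal of the boundary. For $\F\in S^\dagger(\kappa_0)$, the order of vanishing of $\F^{\phi^j}$ along the boundary of a toroidal compactification tends to infinity with $j$. By the theorem on formal functions, $\F^{\phi^j}\in\mathcal I^mS^\dagger(\kappa_0)$ for large $j$. Then
$$\ell(\F)=\ell(U^j\F^{\phi^j})=\alpha^j\ell(\F^{\phi^j})=0 .$$
This contradicts the non-vanishing of $\ell$ on cusp forms.
\end{proof}

\subsection{The cusp form}

\begin{thm}\label{thm:cusp}
Suppose that $L(\frac12,\Pi_K\otimes\chi_K)=0$. Then for some $r\ge1$ there is a non-zero overconvergent cusp form $\F$ of weight $2n+(\lambda,\lambda)$ on $G_{n+r}$ with the following properties.
\begin{enumerate}
\item It is a tame eigenform, with the Satake parameters of
$$(\Pi_K^\vee\otimes\xi)\ \boxplus\ \mathop{\boxplus}_{i=1}^r\big(\tau|\cdot|_K^{\frac12-i}\boxplus(\tau^c)^{-1}|\cdot|_K^{i-\frac12}\big).$$
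\item Its refinement at $\P|\p$ is $\ \xi(\P)J_\p\sqcup\{\tau(\P)p^{i-\frac12}:1\le i\le r\}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $r$ be the least degree in which $\ell$ occurs. It exists by Prop.\ \ref{prop:top}, and $r\ge1$ by Prop.\ \ref{prop:bottom}. By (D2), the overconvergent form $\F=(\ell\otimes1)(P_r\E_N(f))$ is non-zero for some $f$.

\smallskip
{\it $\F$ is cuspidal:} If the last row and column of $T_2$ vanish, then so does the last column of $R$, since $T\ge0$. The restriction of an element of $\mathcal P_r$ to such matrices lies in $\mathcal P_{r-1}$. By Prop.\ \ref{prop:eis}(2) and the minimality of $r$, the coefficient of $\F$ at $(T_2,h_2)$ vanishes. By \eqref{eq:cov} all singular coefficients vanish.

\smallskip
{\it The refinement:} For $R\in M_{a\times b}(\Q_p)$, let $p^{\nu(R)}$ be the index of $\{x\in\Z_p^b:Rx\in\Z_p^a\}$ in $\Z_p^b$. Then $\nu(R)=\nu({}^tR)$. Counting sublattices gives
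\begin{equation}\label{eq:count}
\sum_{A,\,RA\ {\rm integral}}Y^{{\rm ord}\det A}=Y^{\nu(R)}\prod_{j=0}^{b-1}(1-p^jY)^{-1},
\end{equation}
where $A$ runs through $\GL_b(\Q_p)/\GL_b(\Z_p)$. The operator $Z_\P$ of $G_g$ multiplies the $\P$-component of $R$ on the right, and the operator $Z_{\overline\P}$ of $G_n$ multiplies it on the left. By Prop.\ \ref{prop:eis}(3) and \eqref{eq:cov}, their effects on the coefficient of $T$ are given by \eqref{eq:count} for $R$ and ${}^tR$, with $Y=\tau(\P)p^{\frac12-n}X$ and $Y=\tau(\overline\P)p^{\frac12-n}X$ respectively. Hence, on $P_r\E_N(f)$,
$$Z_\P^{G_g}(X)=Z_{\overline\P}^{G_n}\big(\tau(\P)\tau(\overline\P)^{-1}X\big)\prod_{i=1}^r\big(1-\tau(\P)p^{i-\frac12}X\big)^{-1}.$$
By \eqref{eq:B} we have $\tau(\P)\tau(\overline\P)^{-1}B_{\overline\P}=\xi(\P)J_\p$. This proves (2).

\smallskip
{\it The tame eigenvalues:} Over any $F_v$, identity \eqref{eq:count} shows that for $a\le b$ the spherical Hecke algebra of $\GL_b$ acts on the characteristic function of $M_{a\times b}(\O_v)$ through that of $\GL_a$. This is the unramified theta correspondence of type II. In the unitary normalization it sends $\pi$ to $\pi^\vee\boxplus\mathbf 1_{b-a}$, where $\mathbf 1_m$ is the trivial representation of $\GL_m$.

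Apply this to the two blocks $M_{N\times2n}$ and $M_{N\times2g}$ in \eqref{eq:godement}, in weight $k_i$, and put $s=(k_i-N)/2$. We see that the Hecke algebra of $G_g(F_v)$ acts on the spherical section through that of $G_n(F_v)$, by the rule
$$\pi\longmapsto(\pi^\vee\otimes\tau_1\tau_2^{-1})\boxplus(\mathbf 1_r\otimes\tau_1|\cdot|^s)\boxplus(\mathbf 1_r\otimes\tau_2^{-1}|\cdot|^{-s}).$$
This identity passes to the $p$-adic limit, in which $s=-r/2$. As $\Sigma^\vee\otimes\tau/\tau^c=\Pi_K^\vee\otimes\xi$, we obtain (1).
\end{proof}

\section{Non-vanishing results for the central $L$-value}

\subsection{From a central zero to a Selmer class}\label{sect:conditions}
For $i\ge1$ and $j\in\{0,1\}$ consider the representations
\begin{equation}\label{eq:list}
(V\otimes\chi\varepsilon^j)^\vee(i)\qquad\text{and}\qquad(\eta\chi^2\varepsilon^j)^{-1}(i)
\end{equation}
of $G_F$. For the first kind, let $L_\p$ be the image of $H^1(D_\p^+\otimes\chi^{-1}(i-1))$; note that $\varepsilon$ is trivial at $\p$. For the second kind let $L_\p=0$. The Selmer groups consist of the classes unramified outside $S$ and $p$ which lie in $L_\p$ for all $\p|p$.

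\begin{thm}\label{thm:converse}
Let $p$ be as in Sect.\ \ref{sect:refine}, and let $\chi$ be unramified at $p$ with $\eta\chi^2\ne1$. If $L(\frac12,\Pi_K\otimes\chi_K)=0$, then one of the representations \eqref{eq:list} has a non-zero Selmer group.
\end{thm}

\begin{proof}
Let $\F$ and $r$ be as in Thm.\ \ref{thm:cusp}, and let $g=n+r$. The tame eigenvalues of $\F$ correspond to the representation
$$\rho\oplus\bigoplus_{i=1}^r(A_i\oplus A'_i),\qquad\rho=V^\vee(1)|_{G_K}\otimes\xi,\quad A_i=\tau(1-i),\quad A'_i=(\tau^c)^{-1}(i),$$
of $G_K$. The summands are irreducible and pairwise non-isomorphic.

\smallskip
\emph{Step 1: Deformation.}
Extend $\F$ by zero to the PEL Shimura variety and view it at Iwahori level. It has finite slope, so it generates a Hecke module of finite dimension. An eigenvector in this module orders the two halves of the parameters at each $\p$ and defines a point $x$ of the cuspidal eigenvariety. By Brasca \cite{Br} and Bijakowski--Pilloni--Stroh \cite{BPS}, this eigenvariety is equidimensional of the dimension of the weight space, and classical points of very regular weight and small slope accumulate at $x$.

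At these classical points there are Galois representations which are pure of weight $-1$, unramified outside $S$ and $p$, and strictly trianguline at all $\P|p$. Their traces and their parameters $\delta_{\P,1},\dots,\delta_{\P,2g}$ interpolate over the eigenvariety, cf.\ \cite[Ch.\ 7]{BC}. At $x$, the characters $\delta_{\P,1},\dots,\delta_{\P,g}$ are crystalline. By Thm.\ \ref{thm:cusp}(2), their Frobenius eigenvalues are those of $D_\p^+\otimes\xi$ and of $A_1,\dots,A_r$. Their Hodge--Tate numbers are determined by the weight: they are $j-1-n-\lambda_{v,j}$ for $1\le j\le g$, where $\lambda_{v,j}=0$ for $j>n$. Write $h(\cdot)$ for the Hodge--Tate number of the determinant. Then
\begin{equation}\label{eq:weights}
\sum_{j=1}^gh(\delta_{\P,j,x})=h(D_\p^+)+\sum_{i=1}^rh(A_i).
\end{equation}

Fix an irreducible branch of the eigenvariety at $x$. The pseudo-character on it has no summand which specializes to a sum of some of the $A_i$. Indeed, for a summand of dimension $m$ the sum of all Hodge--Tate numbers at all $\P|p$ is $-md$ at the classical points, by purity. So it is $-md$ at $x$, whereas $h(A_i)=i-1\ge0$.

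The reducibility loci are closed \cite[\S1.5]{BC}. We can therefore map a small disc to the branch, with $0\mapsto x$, so that the same holds on the disc and so that its general point is strictly trianguline with parameters $\delta_{\P,j}$. As the specialization at $x$ is multiplicity free, the pseudo-character on the disc is the trace of a semisimple representation over its function field. Some irreducible constituent of this representation specializes to a sum which contains both an $A_i$ and a summand which is none of the $A_i$.

Bella\"iche's form of Ribet's lemma \cite{Be} states that the directed graph of the non-split extensions which occur in reductions of stable lattices of an irreducible, residually multiplicity free representation is strongly connected. Hence there is a stable lattice whose fibre $\mathcal V$ at $0$ has a non-split subquotient
\begin{equation}\label{eq:ext}
0\to X\to\mathcal E\to A_i\to0,\qquad X\in\{\rho,A'_1,\dots,A'_r\}.
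\end{equation}

\emph{Step 2: The local condition.}
Fix $\P|\p$. By Kedlaya--Pottharst--Xiao \cite[Cor.\ 6.3.10]{KPX}, the $(\varphi,\Gamma)$-module of the lattice has a filtration whose graded pieces embed into the modules of rank one attached to the $\delta_{\P,j}$. The cokernels are killed by a power of $t$ and are supported at finitely many points of the disc. No modification of the base is needed, since it is a smooth curve. The $g$-th step of the filtration is saturated, hence locally free, the relative annulus being regular of dimension $2$. Its determinant is attached to $\prod_{j\le g}\delta_{\P,j}$, since this holds outside codimension $2$. Its fibre at $0$ injects into $D_{\rm rig}(\mathcal V)$. Let $\mathcal D$ be the saturation of the image.

Passing to a proper submodule of the same rank strictly decreases $h$. So \eqref{eq:weights} gives
$$h(\mathcal D)\ge h(D_\p^+)+\sum_ih(A_i).$$
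Choose a composition series of $\mathcal V$ which passes through \eqref{eq:ext}, and intersect it with $\mathcal D$. The Frobenius eigenvalues of $\rho$, the $A_i$ and the $A'_i$ are pairwise distinct, and those of $\mathcal D[1/t]$ are known. So the graded pieces of $\mathcal D$ are submodules of full rank of $D_\p^+\otimes\xi$ and of the $D_{\rm rig}(A_i)$, and they are zero in the $A'_i$. The inequality forces them to be equal to these modules.

Thus $D_{\rm rig}(\mathcal E)$ has a submodule which surjects onto $D_{\rm rig}(A_i)$ and meets $D_{\rm rig}(X)$ in $D_\p^+\otimes\xi$ if $X=\rho$, and in $0$ otherwise.

\smallskip
\emph{Step 3: Descent to $F$.}
The extension \eqref{eq:ext} is a non-zero class in $H^1(K,X\otimes A_i^{-1})$. We have
$$\rho\otimes A_i^{-1}=(V\otimes\chi)^\vee(i)|_{G_K},\qquad A'_{i'}\otimes A_i^{-1}=(\eta\chi^2)^{-1}(i+i'-1)|_{G_K}.$$
By Step 2 the class lies in $L_\p$ at both primes above $\p$. So its two eigencomponents under $\Gal(K/F)$ lie in the Selmer groups of \eqref{eq:list} for $j=0$ and $j=1$, and one of them is non-zero.
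\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $F$ be a totally real field. For $1\le i\le t$, let $\Pi_i$ be a unitary cohomological cuspidal automorphic representation of $\GL_{2n_i}(\A_F)$ which admits a Shalika model. Let $\epsilon\in\{\pm1\}^d$. Then there are infinitely many Hecke characters $\chi$ of $F$, of finite order and signature $\epsilon$, such that
$$L(\tfrac12,\Pi_i\otimes\chi)\ne0\qquad\text{for all }i.$$
\end{thm}

\begin{proof}
Choose one field $K$ as in Sect.\ \ref{sect:K} for all the $\Pi_i$, characters $\xi_i$, and a finite-order character $\chi_1$ of signature $\epsilon$. Let $S_0$ be a finite set of rational primes containing $2$ and all primes at which these data ramify, and such that the rings of $S_0$-integers of $F$ and $K$ are principal. Choose $p\notin S_0$ by Prop.\ \ref{prop:prime}. Let $l\ne p$ be an odd prime, and let $q_0\equiv1\bmod l$ be a prime outside $S_0\cup\{p\}$.

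Let $\chi_0$ be the product of $\chi_1$ with the following even Dirichlet characters, composed with the norm: one of order $l$ and conductor $q_0$, and, for each $q\in S_0$, one whose conductor is a large power of $q$. Let $S$ be the set of places above $S_0\cup\{q_0\}$. We apply Prop.\ \ref{prop:twist} to the pairs
$$\big((V_i\otimes\chi_0\varepsilon^j)^\vee,\,1\big),\qquad\big((\eta_i\chi_0^2\varepsilon^j)^{-1},\,2\big),$$
with the local conditions of Sect.\ \ref{sect:conditions}.

Condition (S1) holds because $\chi_0$ is sufficiently ramified, and an inertia element above $q_0$ gives (S3). For the characters, (S2) is trivial. For the other representations its right-hand side is $n_id$, since $V_i$ is symplectic with totally odd multiplier. Every Tate twist of $D_\p^+\otimes\chi_0^{-1}$ has Frobenius eigenvalues of odd weight, so its $H^0$ and $H^2$ vanish and its $H^1$ has dimension $n_i$. Hence the left-hand side of (S2) is at most $n_id$.

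Let $\theta$ be the character given by Prop.\ \ref{prop:twist}, and put $\chi=\chi_0\theta$. Add the places where $\theta$ ramifies to $S$. All the Selmer groups in Thm.\ \ref{thm:converse} vanish. Therefore
$$L(\tfrac12,\Pi_i\otimes\chi)\,L(\tfrac12,\Pi_i\otimes\chi\varepsilon)=L(\tfrac12,\Pi_{i,K}\otimes\chi_K)\ne0$$
for all $i$. The character $\chi$ has signature $\epsilon$ and is ramified at $q_0$. As $q_0$ can be arbitrarily large, there are infinitely many such characters.
\end{proof}

\section{Complementa}\label{sect:compl}

\subsection{Symmetric powers of Hilbert modular forms}
Let $\pi$ be the unitary representation attached to a Hilbert newform without complex multiplication, all of whose weights are even. By Newton--Thorne \cite{NT}, ${\rm Sym}^{2n-1}\pi$ is cuspidal. It is cohomological and has a Shalika model \cite[Sect.\ 8.1]{GR}. Thm.\ \ref{thm:main} gives the following.

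\begin{cor}
Let $\pi_1,\dots,\pi_t$ be such representations over $F$, and let $m\ge1$. For infinitely many finite-order Hecke characters $\chi$ of any given signature,
$$L(\tfrac12,{\rm Sym}^{2n-1}\pi_i\otimes\chi)\ne0\qquad(1\le i\le t,\ 1\le n\le m).$$
In particular, every odd symmetric power $L$-function of a non-CM elliptic curve over $\Q$ has infinitely many Dirichlet twists which do not vanish at the centre.
\end{cor}

\subsection{Modular symbols and periods}
We use the notation of \cite{GR}. Their Main Identity \cite[Thm.\ 6.7.1]{GR} expresses $L(\frac12,\Pi_f\otimes\chi_f)$ as the integral of a cohomology class over the cycle attached to $\GL_n\times\GL_n$. Together with \cite[Thm.\ 7.1.2]{GR}, Thm.\ \ref{thm:main} shows that these cycles detect every $\Pi$, up to twist, and that each period is determined by a central value.

\begin{cor}
Let $\Pi$ be as in Sect.\ \ref{sect:Pi}. For every $\epsilon\in\{\pm1\}^d$ there is a finite-order character $\chi$ such that a top-degree cuspidal class of $\Pi\otimes\chi$ has non-zero restriction to a cycle attached to $\GL_n\times\GL_n$, and such that
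$$\omega^\epsilon(\Pi_f)\ \in\ \Q(\Pi,\eta,\chi)^\times\cdot\frac{L(\frac12,\Pi_f\otimes\chi_f)}{\mathcal G(\chi_f)^n\,\omega(\Pi_\infty)} .$$
\end{cor}

\subsection{$p$-adic $L$-functions}

\begin{cor}
Let $q$ be a prime above which $\Pi$ is unramified and ordinary in the sense of \cite{DJR}. Then for infinitely many finite-order characters $\chi'$, unramified above $q$, the $q$-adic $L$-function of $\Pi\otimes\chi'$ constructed in \cite[Thm.\ B]{DJR} is non-zero.
\end{cor}

\begin{proof}
In the proof of Thm.\ \ref{thm:main}, take $\chi_1$ unramified above $q$ and include $q$ in $S_0$. Then $\chi=\chi'\chi''$, where $\chi'$ is unramified above $q$ and $\chi''$ comes from a Dirichlet character whose conductor is a large power of $q$. The value of the $q$-adic $L$-function of $\Pi\otimes\chi'$ at $\chi''$ is a non-zero multiple of $L(\frac12,\Pi\otimes\chi)$.
\end{proof}

\end{document}
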